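\documentclass{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{condition}{Condition}
\newtheorem*{lemma}{Lemma}
\newtheorem*{cor}{Corollary}
\newtheorem{prop}{Proposition}[section]

\newcommand{\bc}{\mathbb{C}}
\newcommand{\bh}{\mathbb{H}}
\newcommand{\bp}{\mathbb{P}}
\newcommand{\br}{\mathbb{R}}
\newcommand{\bz}{\mathbb{Z}}
\newcommand{\cs}{\mathcal{S}}
\newcommand{\ci}{\mathcal{I}}
\newcommand{\ck}{\mathcal{K}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Complex lengths and McShane identities]{Complex lengths and McShane
identities on orientable and non-orientable surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\noindent We show that the McShane identities of Mirzakhani and Norbury hold for
every $SL(2,\bc)$ representation, discrete or not, for which the exponential
majorant of the series converges. The interior of this set of representations is
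described by Bowditch's Q-conditions, which we prove equivalent to
simple-stability on every surface with boundary of Euler characteristic at most
$-2$.
\end{abstract}

\maketitle

\section{Introduction}

The lengths of the simple closed geodesics on a hyperbolic surface vary with the
metric, yet certain infinite sums of functions of them do not. McShane
\cite{McS} found such sums on surfaces with cusps, Mirzakhani \cite{Mir} on
orientable surfaces with geodesic boundary, and Norbury \cite[Theorem 2]{Nor} on
non-orientable ones. Lengths are functions of traces, so each of these series can
be written down for a representation of the fundamental group in $SL(2,\bc)$.
One can then ask for which representations the identity is true.

For some small surfaces a great deal is known. Bowditch \cite{BowMar} proved the
identity on the punctured torus under conditions on traces alone, his
Q-conditions. Tan, Wong and Zhang \cite{TWZMar,TWZNec} extended this to the
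one-holed torus, where they found necessary and sufficient conditions. There are
related treatments of the punctured Klein bottle \cite{Nor}, the four-holed
sphere \cite{MPT} and the three-holed projective plane \cite{HN,MP}. All of them
use a recursion for traces along a tree, which larger surfaces lack. For general
topology the identity has been proved for particular geometric classes of
representations. In the orientable case these include quasi-Fuchsian groups with
cusps and certain of their limits \cite{AMS}, cone surfaces \cite{TWZCone} and
classical Schottky groups \cite{TWZSch}. In the non-orientable case Huang
\cite{Hua} extended Norbury's identity to quasi-Fuchsian groups with cusps by
analytic continuation. Identities of other kinds, for closed surfaces \cite{LT}
and in higher rank \cite{LM}, will not concern us.

In this paper we treat general topology with no geometric hypothesis. The
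representation need not be discrete, and need not be joined to a Fuchsian one by
a path along which the series converges. We assume only summability at the given
representation, and we then determine the largest open set on which it holds.

Throughout, $\Sigma$ is a compact connected surface, orientable or not, with
$\chi(\Sigma)\leq-2$ and boundary components $\beta_1,\dots,\beta_n$, $n\geq1$.
Let $\cs$ be the set of isotopy classes of two-sided simple closed curves that
are not parallel to the boundary and bound neither a disk nor a M\"obius strip.
Put $\Gamma=\pi_1\Sigma$ and let $\rho:\Gamma\to SL(2,\bc)$ be a representation.
Since $\Gamma$ is free, every representation in $PSL(2,\bc)$ has such a lift. The
\emph{complex length} of a two-sided curve is given by
\[ \tr\rho(\gamma)=-2\cosh\tfrac12l_\gamma,\qquad \re l_\gamma\geq0, \]
where any solution may be chosen. We write $L_j=l_{\beta_j}$.

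The result is easiest to read when there is a single cusp.

\begin{theorem}\label{th:cusp}
Let $n=1$ and let $\rho(\beta_1)$ be parabolic of trace $-2$. Then
\[ \sum_{\gamma_1,\gamma_2}\frac1{1+e^{(l_{\gamma_1}+l_{\gamma_2})/2}}
+\sum_\nu\frac1{1+e^{l_\nu/2}}=\frac12 \]
whenever the left hand side converges absolutely. Here $\{\gamma_1,\gamma_2\}$
runs over unordered pairs in $\cs$ that cobound a pair of pants with $\beta_1$,
and $\nu$ over curves in $\cs$ that cobound a one-holed M\"obius strip with
$\beta_1$.
\end{theorem}

In general the sum is indexed by \emph{pieces}. A piece is an isotopy class of
subsurfaces $P\subset\Sigma$ of one of three types, and $s_P$ denotes the complex
length of its interior boundary.
\begin{itemize}
\item[{\bf D}] A pair of pants bounded by $\beta_1$ and
$\gamma_1,\gamma_2\in\cs$, with $s_P=l_{\gamma_1}+l_{\gamma_2}$.
\item[{\bf R}] A pair of pants bounded by $\beta_1$, $\beta_j$ and
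$\gamma\in\cs$, with $s_P=l_\gamma$.
\item[{\bf E}] A one-holed M\"obius strip bounded by $\beta_1$ and $\nu\in\cs$,
with $s_P=l_\nu$.
\end{itemize}
Define
\begin{equation}\label{eq:r}
r_P=\begin{cases}\dfrac1{1+e^{(L_1+s_P)/2}}&\text{for types {\bf D} and {\bf E},}\\[3mm]
\dfrac{\cosh\frac{L_j}2+e^{-s_P/2}\cosh\frac{L_1}2}
{\cosh\frac{L_j}2+\cosh\frac{L_1+s_P}2}&\text{for type {\bf R},}\end{cases}
\end{equation}
and, using the principal logarithm, Mirzakhani's functions
\[ D(x,y,z)=2\log\frac{e^{x/2}+e^{(y+z)/2}}{e^{-x/2}+e^{(y+z)/2}},\qquad
R(x,y,z)=\log\left(e^x\,\frac{\cosh\frac y2+\cosh\frac{x-z}2}
{\cosh\frac y2+\cosh\frac{x+z}2}\right). \]

\begin{condition}\label{cond}
The sum $\sum_P|e^{-s_P/2}|$ over all pieces is finite.
\end{condition}

\begin{theorem}\label{th:main}
Let $\rho:\Gamma\to SL(2,\bc)$ satisfy Condition~\ref{cond}. Then
$\rho(\beta_1)\neq\pm1$. If $\rho(\beta_1)$ is loxodromic or elliptic then
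\begin{equation}\label{eq:main}
\sum_{\gamma_1,\gamma_2}D(L_1,l_{\gamma_1},l_{\gamma_2})
+\sum_{j=2}^n\sum_\gamma R(L_1,L_j,l_\gamma)+\sum_\nu D(L_1,l_\nu,0)
\equiv L_1\pmod{2\pi i},
\end{equation}
the sums being over pieces of types {\bf D}, {\bf R} and {\bf E} respectively.
If $\rho(\beta_1)$ is parabolic then
\begin{equation}\label{eq:par}
2\sum_{P\ {\rm of\ type}\ {\bf D},{\bf E}}r_P
+\sum_{P\ {\rm of\ type}\ {\bf R}}r_P=1.
\end{equation}
In both cases every summand is defined and the series converges absolutely.
\end{theorem}

For the holonomy of a hyperbolic surface, (\ref{eq:main}) is Norbury's identity.
The signs coming from a lift to $SL(2,\bc)$ cancel, because the three boundary
traces of a hyperbolic pair of pants have negative product. The third sum looks
different in \cite{Nor}, where a piece of type {\bf E} with boundary lengths
$x,y$ contributes $R(x,2z,y)+R(x,2z',y)-x$. Here $z,z'$ are the lengths of its
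two one-sided geodesics, and
$\sinh\frac z2\sinh\frac{z'}2=\cosh\frac{x+y}4\cosh\frac{x-y}4$. Substituting
this relation gives
\[ R(x,2z,y)+R(x,2z',y)-x
=x-2\log\frac{\cosh\frac{x+y}4}{\cosh\frac{x-y}4}=D(x,y,0). \]
This simplification is not new; compare \cite{Sta}.

Suppose that $n=1$, or that all $\rho(\beta_j)$ are parabolic, or that
$|\tr\rho(\beta_j)|>|\tr\rho(\beta_1)|$ for all $j>1$. Then (\ref{eq:r}) bounds
$|r_P|$ below by a positive multiple of $|e^{-s_P/2}|$, so Condition~\ref{cond}
says exactly that the series in the identity converges absolutely. In these cases
the hypothesis of Theorem~\ref{th:main} is necessary as well as sufficient. In
particular Theorem~\ref{th:cusp} is a special case. In general, absolute
convergence of (\ref{eq:main}) alone is not enough, as an example in
Section~\ref{sec:proofs} shows.

It remains to say when Condition~\ref{cond} holds. We say that $\rho$ satisfies
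the \emph{Q-conditions} if no $\gamma\in\cs$ has $\tr\rho(\gamma)\in[-2,2]$ and,
for every $K$, only finitely many $\gamma\in\cs$ have $|\tr\rho(\gamma)|\leq K$.
Fix $o\in\bh^3$ and a free basis of $\Gamma$ dual to a system of arcs cutting
$\Sigma$ into a disk. Write $|g|$ for word length, taken cyclically reduced in
the case of a curve. Following Minsky \cite{Min}, call $\rho$
\emph{simple-stable} if there are $\epsilon,C>0$ such that
\[ d(o,\rho(g)o)\geq\epsilon|g|-C \]
for every subword $g$ of a cyclically reduced word representing a power of a
curve in $\cs$. Neither definition tests boundary curves or one-sided curves.

\begin{theorem}\label{th:Q}
The following are equivalent for $\rho:\Gamma\to SL(2,\bc)$.
\begin{itemize}
\item[(a)] No curve in $\cs$ has trace $\pm2$, and Condition~\ref{cond} holds.
\item[(b)] No curve in $\cs$ has trace $\pm2$, and for every $K$ only finitely
many pieces have $\re s_P\leq K$.
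\item[(c)] $\rho$ satisfies the Q-conditions.
\item[(d)] There is $\epsilon>0$ with $\re l_\gamma\geq\epsilon|\gamma|$ for all
$\gamma\in\cs$.
\item[(e)] $\rho$ is simple-stable.
\end{itemize}
\end{theorem}

\begin{cor}
The representations satisfying the Q-conditions form an open set, on which the
identity holds at every boundary component. This set is the interior of the set
defined by Condition~\ref{cond}. It contains all Schottky representations, all
quasi-Fuchsian representations of $\Sigma$ with cusps, and some non-discrete
representations.
\end{cor}

The equivalence of the Q-conditions with stability is due to Lee and Xu \cite{LX}
and Series \cite{Ser} for the one-holed torus, and to Schlich \cite{Sch} for the
four-holed sphere. Nair \cite[Question 1.6]{Nai} asks, for real representations,
whether it holds on every punctured surface. Theorem~\ref{th:Q} shows that it
does, with the Q-conditions in the form above. On the small surfaces a single
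value of $K$ is known to suffice, and we do not prove this in general. Nor do we
give a criterion for Condition~\ref{cond} when a curve in $\cs$ is parabolic,
although Theorem~\ref{th:main} allows such curves.

The proofs compare $\rho$ with an infinite family of real hyperbolic surfaces,
one for each of a family of ideal triangulations. Each is a pleated surface in
the sense of Thurston \cite{Thu}, straightened out. Gupta and Su \cite{GS} used
this construction to dominate a complex representation by a Fuchsian one. The
observation behind Theorem~\ref{th:main} is that domination bounds the terms of
the real identity by the terms in Condition~\ref{cond}, uniformly over the
family. The real identity then controls the remainder in the complex one.

Section~\ref{sec:gaps} recalls the gaps underlying the real identity and computes
their complex sizes. Section~\ref{sec:twist} rules out degenerate triangles.
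Theorem~\ref{th:main} is proved in Section~\ref{sec:straight}, and
Theorem~\ref{th:Q} and the corollary in Section~\ref{sec:Q}.

\section{Gaps and trace identities}\label{sec:gaps}

\subsection{Gaps}
Give the interior of $\Sigma$ an auxiliary complete hyperbolic metric of finite
area. An \emph{arc} between boundary components is represented by an embedded
geodesic between the corresponding cusps. Let $V\subset\partial\bh^2$ be the set
of parabolic points. Fix $v_0\in V$ over $\beta_1$ and a generator $\alpha$ of
its stabiliser, and order the line $\partial\bh^2-\{v_0\}$ so that $\alpha$ moves
points to the right. Let $W$ be the set of $w\in\Gamma v_0-\{v_0\}$ for which the
geodesic $(v_0,w)$ projects to an arc.

A piece $P$ is a regular neighbourhood of one arc, its \emph{spine}, together
with the boundary components at the ends of that arc. Take a lift $(v_0,w)$ of
the spine. A lift of an interior boundary curve of $P$ runs along each side of
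it. Let $\gamma_I$ and $\gamma_I'$ generate the stabilisers of the lifts on the
left and on the right, both translating in the direction from $v_0$ to $w$. The
open interval $I$ from the attracting point of $\gamma_I$ to that of $\gamma_I'$
is a \emph{gap} of $P$. Modulo $\alpha$, pieces of types {\bf D} and {\bf E} have
two gaps and pieces of type {\bf R} have one.

We need these elements explicitly. For types {\bf D} and {\bf E} write $w=gv_0$,
choosing $g$ so that $(v_0,g^{-1}v_0)$ is the next lift of the spine to the left
of $(v_0,w)$. The next one to the right is then $(v_0,\alpha g^{-1}v_0)$. The
elements $g$ and $g\alpha^{-1}$ carry these neighbours onto $(v_0,w)$. They
preserve sides in type {\bf D} and exchange them in type {\bf E}. For type
{\bf R}, the lift on the right is the image under $\alpha$ of the lift on the
left. Hence
\begin{equation}\label{eq:ends}
\begin{array}{lll}
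{\bf D}:&\gamma_I=g,&\gamma_I'=g\alpha^{-1},\\
{\bf E}:&\gamma_I=g\alpha^{-1}g,&\gamma_I'=g^2\alpha^{-1},\\
{\bf R}:&\gamma_I=\alpha^{-1}(\gamma_I')^{-1}\alpha,\quad&\gamma_I'=\beta\alpha^{-1},
\end{array}
\end{equation}
where $\beta$ is a generator of the stabiliser of $w$.

Now let $Y$ be a hyperbolic structure on $\Sigma$ in which each $\beta_j$ is a
geodesic or a cusp. Place a fixed point of $\alpha$ at $\infty$. Let
$J_Y\subset\br$ be the half-line on the side of the axis of $\alpha$ that
contains the surface, or all of $\br$ if $\beta_1$ is a cusp. The attracting
points of $\gamma_I$ and $\gamma_I'$ bound an interval $I(Y)\subset J_Y$. We use
the real identity in the following form.

\begin{prop}[McShane, Mirzakhani, Norbury]\label{prop:real}
The gaps are pairwise disjoint. Each point of $W$ lies in a gap, and each gap
contains at most six points of $W$. For every $Y$ the intervals $I(Y)$ cover
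$J_Y$ up to a set of measure zero.
\end{prop}

This is what the proof of \cite[Theorem 2]{Nor} establishes, following
\cite{McS,Mir}. The geodesics perpendicular to $\beta_1$ that head into a gap of
$P$ are those that hit themselves or $\partial\Sigma$ before leaving $P$. Such a
geodesic determines $P$, and almost every perpendicular is of this kind. A point
of $W$ gives a perpendicular that returns to $\beta_1$, and a piece contains at
most three arcs from $\beta_1$ to itself. Given disjointness, the statement about
measure is the identity (\ref{eq:main}) or (\ref{eq:par}) for $Y$. It passes to
surfaces with cusps by letting boundary lengths tend to zero, as in \cite{Hua}.
Dominated convergence applies because the lengths of curves in $\cs$ stay above a
fixed multiple of their word lengths.

\subsection{Complex gaps}
Conjugate $\rho$ so that $A=\rho(\alpha)$ has eigenvector $(1,0)$ with eigenvalue
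$a=-e^{L_1/2}$, and so that $A$ is diagonal if it is not parabolic. Thus $A$ acts
on $\bc$ as an affine map $z\mapsto Az$ with multiplier $e^{L_1}$. Write $[u,u']$
for the determinant of two vectors and $c(G)$ for the lower left entry of a
matrix. If $G\in SL(2,\bc)$ has eigenvector $(z,1)$ with eigenvalue $t$, then
computing $\tr AG$ in the basis $(1,0),(z,1)$ gives
\begin{equation}\label{eq:trace}
c(G)\,(Az-z)=a\left(\tr AG-\frac at-\frac ta\right).
\end{equation}
The fixed point of a parabolic element counts as attracting in what follows.

\begin{prop}\label{prop:size}
Let $I$ be a gap of $P$. Suppose that $\rho(\gamma_I)$ and $\rho(\gamma_I')$ are
loxodromic or parabolic and that neither shares a fixed point with $A$. Let
$\xi_I,\xi_I'\in\bc$ be their attracting fixed points. Then the denominator of
$r_P$ is non-zero and
\begin{equation}\label{eq:size}
\xi_I'-\xi_I=r_P\,(A\xi_I-\xi_I).
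\end{equation}
\end{prop}

\begin{proof}
We drop the subscripts on $\xi,\xi',s$. Let $u,u'$ be attracting eigenvectors of
$\rho(\gamma_I),\rho(\gamma_I')$. In types {\bf D} and {\bf E} we have
\[ [Au,u']=[\rho(g)u,\rho(g\alpha^{-1})u']=e^{s/2}[u,u']. \]
In type {\bf D} this is because the two eigenvalues are $-e^{l_{\gamma_1}/2}$ and
$-e^{l_{\gamma_2}/2}$. In type {\bf E} we may take $u'=\rho(g)u$, and then
$\rho(g\alpha^{-1})u'=-e^{s/2}u$. In coordinates the equation reads
$a^{-1}(A\xi-\xi')=e^{s/2}(\xi-\xi')$, that is
\[ A\xi-\xi=(1+e^{(L_1+s)/2})(\xi'-\xi). \]
The left hand side is non-zero, which gives both claims.

In type {\bf R} put $G=\rho(\gamma_I')$ and $t=-e^{s/2}$. By (\ref{eq:ends}) the
fixed points of $G$ are $\xi'$ and $A\xi$, with eigenvalues $t$ and $1/t$. So
$c(G)(\xi'-A\xi)=t-1/t$. Also $\tr AG=\tr\rho(\beta_j)$, so (\ref{eq:trace}) at
$z=A\xi$ gives
\[ c(G)\,a^2(A\xi-\xi)=-2a\left(\cosh\tfrac{L_j}2+\cosh\tfrac{L_1+s}2\right). \]
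Again the left hand side is non-zero. Dividing,
\[ \frac{\xi'-\xi}{A\xi-\xi}
=1-\frac{e^{L_1/2}\sinh\frac s2}{\cosh\frac{L_j}2+\cosh\frac{L_1+s}2}=r_P.
\qedhere \]
\end{proof}

The proposition applies in particular to the holonomy of a hyperbolic structure,
through $PGL(2,\br)\subset PSL(2,\bc)$.

\section{Twisting along a curve}\label{sec:twist}

In this section and in Section~\ref{sec:dom} we assume that $\rho$ satisfies
either Condition~\ref{cond} or statement (b) of Theorem~\ref{th:Q}. Choosing a
fixed point for the holonomy of each boundary component gives an equivariant map
$p:V\to\bc\bp^1$, and we take $p(v_0)=\infty$.

Call $\gamma\in\Gamma$ a \emph{lasso} if it is represented by a loop that follows
an embedded path from $\beta_1$ to a curve in $\cs$, goes once around the curve
and returns, where the path meets the curve only at its endpoint. The elements
$\gamma_I^{\pm1}$ and $(\gamma_I')^{\pm1}$ are lassos.

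\begin{prop}\label{prop:twist}
Let $\gamma$ be a lasso. Then $G=\rho(\gamma)$ is loxodromic or parabolic and
shares no fixed point with $A$. Moreover there are $w_k\in W$ converging to the
attracting point of $\gamma$ such that $p(w_k)$ converges to the attracting fixed
point of $G$.
\end{prop}

\begin{proof}
Cut $\Sigma$ along the curve and the path. Let $\Sigma'$ be the component that
contains the far side of the curve. If the curve separates then
$\chi(\Sigma')\leq-1$ by the definition of $\cs$. Otherwise
$\chi(\Sigma')=\chi(\Sigma)+1\leq-1$. So $\Sigma'$ contains a homotopically
non-trivial two-sided simple closed curve that is not parallel in $\Sigma'$ to
that far side. Extend the path across the first curve and through $\Sigma'$ to
the new one. Going around the new curve defines $\delta\in\Gamma$, which does not
commute with $\gamma$.

We have $\delta v_0\in W$. With a suitable orientation of $\delta$, a
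neighbourhood of $\beta_1$ and the corresponding arc is a pair of pants with
boundary $\alpha$, $\delta$, $\alpha\delta$. Since $\chi(\Sigma)\leq-2$, at least
one of $\delta,\alpha\delta$ is in $\cs$. If the other bounds a M\"obius strip or
is parallel to the boundary, attach that strip or annulus. The result is a piece
$P_0$.

The Dehn twist along the curve of $\gamma$ fixes $\alpha$ and sends $\delta$ to
$\gamma\delta\gamma^{-1}$. Its $k$th power produces a piece $P_k$ and a point
\begin{equation}\label{eq:wk}
w_k=\gamma^k\delta\gamma^{-k}v_0\in W.
\end{equation}
As $\delta$ does not fix the repelling point of $\gamma$, the $w_k$ converge to
the attracting point as $k\to+\infty$. The $P_k$ are distinct. Otherwise they
would be periodic in $k$, so the $w_k$ would lie in finitely many orbits of
$\alpha$, and such a set has no accumulation point in the line.

Put $\Delta=\rho(\delta)$ and $M_k=G^k\Delta G^{-k}$. The interior boundary
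curves of $P_k$ are among $\delta$ and $\alpha\gamma^k\delta\gamma^{-k}$, so
\[ |e^{s_{P_k}/2}|\leq C(1+|\tr AM_k|). \]
Our assumption on $\rho$ therefore has two consequences.

(i) $\tr AM_k$ is unbounded as $k\to+\infty$ and as $k\to-\infty$.

(ii) If $G$ is parabolic then $\tr AM_k$ is not $O(k)$ as $k\to+\infty$. Indeed
Condition~\ref{cond} must hold in this case, and $\sum1/k$ diverges.

By (i), $G$ is neither elliptic nor $\pm1$. Suppose that $A$ and $G$ have a
common eigenvector. If $G$ is loxodromic then $G^{-k}AG^k$ is bounded in one of
the two directions, and if $G$ is parabolic then it is $O(k)$. Since
$\tr AM_k=\tr(G^{-k}AG^k\Delta)$, this contradicts (i) or (ii).

Finally write $G=t\Pi+t^{-1}\Pi'$ with $|t|>1$ and complementary projections
$\Pi,\Pi'$, or $G=\pm(1+N)$ with $N^2=0$. As $k\to+\infty$,
\[ M_k=t^{2k}\Pi\Delta\Pi'+O(1)\qquad\text{or}\qquad M_k=-k^2N\Delta N+O(k). \]
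By (i) and (ii) the leading coefficient is non-zero. Its image and its kernel are
then both the attracting eigenline of $G$, which does not contain $(1,0)$. So
$p(w_k)=M_k\infty$ converges to the attracting fixed point.
\end{proof}

In particular $A\neq\pm1$, the group $\rho(\Gamma)$ has no fixed point in
$\bc\bp^1$, and Proposition~\ref{prop:size} applies to every gap.

\begin{prop}\label{prop:nondeg}
We have $p(w)\neq\infty$ for all $w\in W$, and $\tr\rho(\mu)\neq0$ for every
one-sided simple closed curve $\mu$.
\end{prop}

\begin{proof}
Let $w=gv_0$. A neighbourhood of $\beta_1$ and the arc of $w$ has fundamental
group $\langle\alpha,g\rangle$. One of its boundary curves is in $\cs$ because
$\chi(\Sigma)\leq-2$, so this group contains a lasso. By
Proposition~\ref{prop:twist} its image cannot fix $\infty$. For the second
statement, an arc going around a M\"obius neighbourhood of $\mu$ gives
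$\mu^2v_0\in W$ for a suitable representative $\mu\in\Gamma$. If
$\tr\rho(\mu)=0$ then $\rho(\mu^2)=-1$ and $p(\mu^2v_0)=\infty$.
\end{proof}

\section{Straightened surfaces}\label{sec:straight}

\subsection{Domination}\label{sec:dom}
A maximal family of disjoint arcs from $\beta_1$ to itself cuts the surface into
triangles and $n-1$ once-punctured monogons. Add one arc to the puncture inside
each monogon. By a \emph{triangulation} $T$ we always mean one obtained in this
way, and its \emph{edges} are taken in the universal cover.

The two ends of an edge have different images under $p$. For edges with both ends
in $\Gamma v_0$ this is Proposition~\ref{prop:nondeg}. Any other edge $(v,w)$
lies in a triangle $(v,w,\beta v)$ with $v\in\Gamma v_0$ and $\beta w=w$, and
$p(v)=p(w)$ would give $p(v)=p(\beta v)$.

We now straighten the pleated surface defined by $T$ and $p$, as in \cite{GS}. We
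need more than a comparison of translation lengths, so we work with determinants,
in the manner of Penner's $\lambda$-lengths \cite{Pen}. Choose a vector
$u_v\in\bc^2$ spanning $p(v)$ for each $v\in V$, with $u_{v_0}=(1,0)$. Define
$\kappa$ by $\rho(g)u_v=\kappa(g,v)u_{gv}$.

Proceeding one triangle at a time through the dual tree, choose
$\hat u_v\in\br^2$ so that
\[ |[\hat u_v,\hat u_w]|=|[u_v,u_w]|\quad\text{for every edge }(v,w), \]
and so that adjacent triangles determine ideal triangles of $\bh^2$ on opposite
sides of their common edge. These requirements determine the $\hat u_v$ up to
signs and one overall real matrix of determinant $\pm1$. Normalise
$\hat u_{v_0}=(1,0)$. For each $g$ the vectors $|\kappa(g,v)|\hat u_{gv}$ satisfy
the same requirements. Hence there is a representation
$\rho_T:\Gamma\to PGL(2,\br)$, written with matrices of determinant $\pm1$, such
that
\[ \rho_T(g)\hat u_v=\pm|\kappa(g,v)|\,\hat u_{gv}. \]
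This is the holonomy of a surface glued from ideal triangles. Its completion is a
hyperbolic structure $Y_T$ on $\Sigma$ with geodesic boundary or cusps
\cite{Thu}. Taking $g$ to fix $v$ shows that $\beta_j$ has length $\re L_j$ in
$Y_T$, whatever $T$ is. Let $\eta(v)\in\br\cup\{\infty\}$ be the point defined by
$\hat u_v$. After a reflection we may assume that $\eta$ is increasing on
$V-\{v_0\}$.

\begin{prop}\label{prop:dom}
Let $T$ be a triangulation.
\begin{itemize}
\item[(i)] For all $g\in\Gamma$ we have $|c(\rho(g))|\leq|c(\rho_T(g))|$ and
$|\tr\rho(g)|\leq|\tr\rho_T(g)|$. For all $\gamma\in\cs$ we have
$\re l_\gamma\leq l_\gamma(Y_T)$.
\item[(ii)] If $(v_0,w)$ and $(v_0,w')$ are edges then
$|p(w)-p(w')|\leq|\eta(w)-\eta(w')|$.
\item[(iii)] There is a $(\rho_T,\rho)$-equivariant map $f_T$ from the union of
the edges in $\bh^2$ to $\bh^3$ that does not increase distances and is isometric
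on each edge.
\end{itemize}
\end{prop}

\begin{proof}
We first show that
\begin{equation}\label{eq:dom}
|[u_v,\rho(g)u_w]|\leq|[\hat u_v,\rho_T(g)\hat u_w]|\qquad(v,w\in V,\ g\in\Gamma).
\end{equation}
It suffices to treat $g=1$, and we use induction on the number of edges crossing
$(v,w)$. If there are none, equality holds. Otherwise let $(v_1,v_2)$ be one of
them. The Pl\"ucker relation gives
\[ |[u_v,u_w][u_{v_1},u_{v_2}]|\leq
|[u_v,u_{v_1}][u_w,u_{v_2}]|+|[u_v,u_{v_2}][u_w,u_{v_1}]|. \]
For the real vectors this is an equality, Ptolemy's relation, since the two
geodesics cross. Each pair on the right is crossed by fewer edges than $(v,w)$,
and (\ref{eq:dom}) follows.

(i) The first inequality is (\ref{eq:dom}) with $v=w=v_0$. An element $g\neq1$
has an axis in the dual tree. Let $(v,w)$ be an edge crossed by this axis. Then
$\rho_T(g)$ maps one of the two intervals bounded by $\eta(v),\eta(w)$ into
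itself. So in the basis $\hat u_v,\pm\hat u_w$, with the appropriate sign, no two
of its entries have opposite signs. By (\ref{eq:dom}) these entries dominate in
modulus the entries of $\rho(g)$ in the basis $u_v,u_w$. This proves the
inequality for traces. Applying it to powers gives the one for lengths.

(ii) We have $p(w)-p(w')=[u_w,u_{w'}]/([u_{v_0},u_w][u_{v_0},u_{w'}])$, and the
same formula holds for $\eta$. The denominators have equal moduli, and
(\ref{eq:dom}) compares the numerators.

(iii) A basis $b_1,b_2$ of $\bc^2$ with $|[b_1,b_2]|=1$ defines a point of
$\bh^3$, namely the Hermitian norm for which it is orthonormal. Real bases define
points of $\bh^2$. The distance $d$ between two such points satisfies
$2\cosh d=\sum_{i,j}|[b_i,b_j']|^2$. The points of the edge $(v,w)$ are given by
the bases $t\hat u_v,t'\hat u_w$ with $t,t'>0$ and
$tt'|[\hat u_v,\hat u_w]|=1$. Send such a point to the point given by
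$tu_v,t'u_w$. This map is equivariant and isometric on edges, and by
(\ref{eq:dom}) it does not increase distances.
\end{proof}

\subsection{Proof of the identity}\label{sec:proofs}
Proposition~\ref{prop:dom}(ii) compares points of $W$ whose arcs do not cross. To
compare any two points we use a familiar surgery on arcs, as in \cite{HPW},
keeping track of the order.

\begin{lemma}
If $w<w'$ are in $W$, there is a chain $w=x_0<x_1<\dots<x_N=w'$ in $W$ such that
the arcs of consecutive points do not cross.
\end{lemma}

\begin{proof}
Let $\omega,\omega'$ be the arcs of $w,w'$. We use induction on their number of
crossings, which we may assume is positive. Follow $(v_0,w)$ from $v_0$ until it
first meets a lift of $\omega'$. This lift does not end at $v_0$ and does not
cross $(v_0,w')$, so its right endpoint $w''$ satisfies $w<w''\leq w'$. Turn
along it towards $w''$. The resulting path projects to an embedded arc
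$\omega''$, so $w''\in W$. Pushed slightly to the inside of the turn, $\omega''$
is disjoint from $\omega'$ and crosses $\omega$ fewer times than $\omega'$ does.
Thus $w''\neq w'$, and the induction hypothesis applies to $w<w''$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Fix a gap $I_0$, and let $\ci$ be the set of gaps $I$ with
$I_0\leq I\leq\alpha I_0$. For a gap $I$ of a piece $P$ put $r_I=r_P$ and
$m(I)=|e^{-s_P/2}|$, and let $s_I(Y_T)$ be the length of the interior boundary of
$P$ in $Y_T$. By Condition~\ref{cond}, $\sum_{I\in\ci}m(I)<\infty$. The constants
below may depend on $\rho$ and $I_0$ but not on $T$.

Write $A_T=\rho_T(\alpha)$. Let $\eta_0$ be the left end of $I_0(Y_T)$, and let
$h_T=A_T\eta_0-\eta_0$ be the width of one period. The function $A_Tz-z$ is
affine and non-decreasing, and it is at most $e^{\re L_1}h_T$ on
$[\eta_0,A_T\eta_0]$. The value of $r_I$ on $Y_T$ is at most a constant times
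$e^{-s_I(Y_T)/2}$. For large $s_I(Y_T)$ this follows from (\ref{eq:r}), since the
boundary lengths are fixed. For bounded $s_I(Y_T)$ it holds because $I$ is
disjoint from $\alpha I$, so the value is at most $1$. Now
Propositions~\ref{prop:size} and~\ref{prop:dom}(i) bound the Euclidean length of
$I(Y_T)$:
\begin{equation}\label{eq:gapbound}
|I(Y_T)|\leq C_1h_T\,e^{-s_I(Y_T)/2}\leq C_1h_T\,m(I)\qquad(I\in\ci).
\end{equation}

\emph{The widths $h_T$ are bounded.} By Proposition~\ref{prop:real},
$h_T\leq\sum_{I\in\ci}|I(Y_T)|$. So $\sum_{I\in\ci}e^{-s_I(Y_T)/2}\geq1/C_1$.
Choose a finite set $\ci_0\subset\ci$ outside which the $m(I)$ sum to less than
$1/(2C_1)$. Then for each $T$ some $I\in\ci_0$ has $s_I(Y_T)\leq C_2$.

For this $I$ we claim that one of $\gamma=\gamma_I'$ and $\gamma=\gamma_I^{-1}$
has both $|\tr\rho_T(\gamma)|$ and $|\tr\rho_T(\alpha\gamma)|$ bounded. The first
trace is bounded for either choice. By (\ref{eq:ends}), $\alpha\gamma_I'$ is
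conjugate to $\gamma_I$ in type {\bf D} and to $\beta$ in type {\bf R}. In type
{\bf E}, the elements $\alpha\gamma_I'$ and $\alpha\gamma_I^{-1}$ are conjugate
to $g^2$ and $(g\alpha^{-1})^{-2}$. One of these has bounded trace, because in
$SL(2,\bc)$
\[ \tr g\cdot\tr g\alpha^{-1}=\tr\gamma_I'+\tr\alpha. \]
This proves the claim. Let $z$ be the end of $I(Y_T)$ fixed by $\rho_T(\gamma)$.
Proposition~\ref{prop:dom}(i) and (\ref{eq:trace}) for $\rho_T$ give
\[ |c(\rho(\gamma))|\,h_T\leq|c(\rho_T(\gamma))|\,(A_Tz-z)\leq C_3. \]
The element $\gamma$ belongs to a fixed finite set, and $c(\rho(\gamma))\neq0$ by
Proposition~\ref{prop:twist}. So $h_T$ is bounded.

\emph{The distance between two gaps.} Let $w<w'$ be points of $W$ lying in gaps
from $\ci$. Let $m[w,w']$ be the sum of $m(I)$ over the gaps that meet $[w,w']$.
If the arcs of $w$ and $w'$ do not cross, choose $T$ containing both. By
Propositions~\ref{prop:dom}(ii) and~\ref{prop:real}, and (\ref{eq:gapbound}),
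\[ |p(w)-p(w')|\leq\eta(w')-\eta(w)
\leq\sum_{I\cap[w,w']\neq\emptyset}|I(Y_T)|\leq C_4\,m[w,w']. \]
For general $w<w'$, add these inequalities along a chain given by the lemma. A
gap contains at most six points of the chain, so it meets at most seven of its
intervals. Hence $|p(w)-p(w')|\leq7C_4\,m[w,w']$.

Now take $I<J$ in $\ci$. Let $w$ tend to the right end of $I$ and $w'$ to the
left end of $J$, along the sequences of Proposition~\ref{prop:twist}. Since $I$
and $J$ contain only finitely many points of $W$, these two ends are distinct and
eventually $I<w<w'<J$. In the limit,
\begin{equation}\label{eq:key}
|\xi_J-\xi_I'|\leq7C_4\sum_{I<I'<J}m(I').
\end{equation}

\emph{Summation.} Choose finitely many gaps $I_0<I_1<\dots<I_N=\alpha I_0$ and
put $\varepsilon_i=\xi_{I_{i+1}}-\xi_{I_i}'$ for $0\leq i<N$. By (\ref{eq:key}),
$\sum|\varepsilon_i|\to0$ as the chosen gaps exhaust $\ci$. Note that
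$\xi_{I_N}=A\xi_{I_0}$, and that $\sum_{I\in\ci}|r_I|<\infty$ by (\ref{eq:r}) and
Condition~\ref{cond}.

If $A$ is parabolic then $Az=z+b$ with $b\neq0$, and (\ref{eq:size}) gives
\[ b=\xi_{I_N}-\xi_{I_0}=b\sum_{i<N}r_{I_i}+\sum_{i<N}\varepsilon_i. \]
In the limit this is (\ref{eq:par}).

Otherwise $Az=e^{L_1}z$. Then $\xi_I$ and $\xi_I'$ are non-zero, and
$q_I=\xi_I'/\xi_I=1+(e^{L_1}-1)r_I$. From
$\xi_{I_{i+1}}=q_{I_i}\xi_{I_i}+\varepsilon_i$ we get
\[ e^{L_1}\xi_{I_0}=\xi_{I_0}\prod_{i<N}q_{I_i}
+\sum_{i<N}\varepsilon_i\prod_{i<j<N}q_{I_j}. \]
All the products are bounded by $\exp\sum_{I\in\ci}|q_I-1|$, so in the limit
\[ \prod_{I_0\leq I<\alpha I_0}q_I=e^{L_1}. \]
By (\ref{eq:r}), $\log q_I$ equals $\frac12D(L_1,l_{\gamma_1},l_{\gamma_2})$,
$R(L_1,L_j,l_\gamma)$ or $\frac12D(L_1,l_\nu,0)$ according as the type is
{\bf D}, {\bf R} or {\bf E}. The pieces contribute two, one and two gaps
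respectively, and (\ref{eq:main}) follows.
\end{proof}

Here is the example promised in the introduction. On the four-holed sphere, send
$\beta_j$ to the involution $z\mapsto c_j/z$, where $c_1c_3=c_2c_4$ and the $c_j$
are otherwise generic. Every curve in $\cs$ is loxodromic and we may take every
$L_j=\pi i$. All pieces are of type {\bf R}, and $R(\pi i,\pi i,z)=0$. So the
left hand side of (\ref{eq:main}) vanishes term by term while the right hand side
is $\pi i$.

\section{The domain of convergence}\label{sec:Q}

\subsection{Compactness}
Assume (b) of Theorem~\ref{th:Q}. By Proposition~\ref{prop:twist} every curve in
$\cs$ is loxodromic. Let $\mathcal T$ be the Teichm\"uller space of marked
hyperbolic structures on $\Sigma$ with boundary lengths $\re L_j$.

We use two standard facts about $\mathcal T$. The first is Bers' theorem: every
$Y\in\mathcal T$ can be cut into pairs of pants along disjoint simple closed
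geodesics, one-sided or two-sided, whose lengths are bounded independently of $Y$
\cite{Bus,BS}. The second is that the total length of a finite family of curves
filling $\Sigma$ is a proper function on $\mathcal T$ \cite{Ker}.

The next statement is modelled on the compactness of pleated surfaces in a
hyperbolic 3-manifold. The finiteness in (b) takes the place of discreteness.

\begin{prop}\label{prop:compact}
The surfaces $Y_T$ lie in a compact subset of $\mathcal T$.
\end{prop}

\begin{proof}
Take a sequence $Y_k$ of these surfaces. Apply Bers' theorem and pass to a
subsequence. We obtain homeomorphisms $\phi_k$, preserving each $\beta_j$, such
that the structures $Z_k=\phi_k^*Y_k$ have bounded twists and convergent lengths
along one fixed pants decomposition. Call a curve of the decomposition
\emph{pinched} if its length tends to zero. A curve that crosses no pinched curve
has bounded length in $Z_k$. So if the boundary of a piece $P$ crosses no pinched
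curve, then $\re s_{\phi_k(P)}$ is bounded by Proposition~\ref{prop:dom}(i). By
(b), $\phi_k(P)$ then takes only finitely many values.

Suppose that some curve is pinched. Then some pinched curve $\gamma$ is joined to
$\beta_1$ by an embedded path whose interior misses all pinched curves. If
$\gamma$ is two-sided, then $\beta_1$, the path and $\gamma$ span a pair of
pants. After attaching a M\"obius strip or an annulus if necessary, this is a
piece $P$ with $\gamma$ in its boundary. If $\gamma$ is one-sided, their
neighbourhood is a piece $P$ of type {\bf E}, and $\gamma$ is one of its two
one-sided curves. In both cases $\partial P$ crosses no pinched curve. So along a
subsequence $\phi_k(\gamma)$ is a fixed curve $\gamma'$, whose length in $Y_k$
tends to zero.

If $\gamma'$ is two-sided, Proposition~\ref{prop:dom}(i) gives
$\re l_{\gamma'}=0$, although $\gamma'$ is loxodromic. If it is one-sided, the
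same proposition gives
\[ |\tr\rho(\gamma')|\leq2\sinh\tfrac12l_{\gamma'}(Y_k)\to0, \]
contrary to Proposition~\ref{prop:nondeg}.

So no curve is pinched. The same construction of $P$ now shows that
$\phi_k(\gamma)$ takes finitely many values for every simple closed curve
$\gamma$ that is one-sided or in $\cs$. Choose a finite family of such curves
filling $\Sigma$. Along a subsequence its image under $\phi_k$ is a fixed filling
family, which has bounded length in $Y_k$. Hence $Y_k$ has a convergent
subsequence.
\end{proof}

\subsection{Proofs}

\begin{proof}[Proof of Theorem~\ref{th:Q}]
Since $\re l_\gamma=\lim d(o,\rho(\gamma^k)o)/k$, (e) implies (d). Clearly (d)
implies (c) and (a) implies (b). A piece is determined by its one or two interior
boundary curves, so (c) implies (b). A simple closed curve is determined by its
intersection numbers with the arcs of a fixed triangulation, so the number of
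$\gamma\in\cs$ with $|\gamma|\leq N$ is bounded by a polynomial in $N$. Thus (d)
implies (a). It remains to show that (b) implies (e).

By Proposition~\ref{prop:compact} we may conjugate each $\rho_T$, and adjust
$f_T$ accordingly, so that all $\rho_T$ lie in a compact set $\ck$ of holonomies
of structures in $\mathcal T$. Fix $y_*\in\bh^2$. For $\gamma\in\cs$, written as
a cyclically reduced word, let $g_i$ ($i\in\bz$) be the successive vertices of
its axis in the Cayley tree. We use two uniform estimates.

(i) There are $B,\epsilon>0$ such that, for all $\sigma\in\ck$ and
$\gamma\in\cs$, the axis of $\sigma(\gamma)$ contains points $y_i$ with
\[ d(y_i,\sigma(g_i)y_*)\leq B,\qquad d(y_i,y_j)\geq\epsilon|i-j|. \]

(ii) There is $C$ such that, for all $T$ and $g\in\Gamma$, a point $y$ of an edge
with $d(y,\rho_T(g)y_*)\leq B+2$ satisfies $d(f_T(y),\rho(g)o)\leq C$.

For (i), realise the arcs dual to the basis as geodesics that are perpendicular
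to the boundary or run into cusps. They cut out a fundamental polygon $F$. The
axis crosses the polygons $\sigma(g_i)F$ in order, and we let $y_i$ be the point
where it enters $\sigma(g_i)F$. Simple closed geodesics avoid the cusp
neighbourhoods bounded by horocycles of length one. Outside these neighbourhoods
$F$ is compact and its sides along the arcs are disjoint. Compactness of $\ck$
makes the resulting bounds uniform.

For (ii), equivariance reduces us to $g=1$. The generators move $y$ a bounded
distance under $\rho_T$, so by Proposition~\ref{prop:dom}(iii) they move $f_T(y)$
a bounded distance under $\rho$. The set of points of $\bh^3$ with this property
is bounded, since a limit point at infinity would be fixed by $\rho(\Gamma)$.

Now fix $\gamma\in\cs$. It is conjugate to a lasso. Since (i) and (ii) are
invariant under translation by $\Gamma$, we may suppose that it is a lasso, with
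the $g_i$ translated accordingly. Let $T_k$ be a triangulation containing the arc
of the point $w_{2k}$ in (\ref{eq:wk}). Pass to a subsequence so that
$\rho_{T_k}\to\sigma\in\ck$. Translating $(v_0,w_{2k})$ by $\gamma^{-k}$ shows
that
\[ (\gamma^{-k}v_0,\ \gamma^k\delta\gamma^{-2k}v_0) \]
is an edge of $T_k$. Neither $\sigma(\alpha)$ nor $\sigma(\delta)$ shares a fixed
point with the hyperbolic element $\sigma(\gamma)$. So the realisations of these
edges for $\rho_{T_k}$ converge to the axis of $\sigma(\gamma)$.

Given $i$ and $j$, for large $k$ this single edge contains points $y,y'$ within
distance $1$ of $y_i,y_j$, and within $B+2$ of
$\rho_{T_k}(g_i)y_*,\rho_{T_k}(g_j)y_*$. As $f_{T_k}$ is isometric on the edge,
\[ d(\rho(g_i)o,\rho(g_j)o)\geq d(y,y')-2C\geq\epsilon|i-j|-2-2C. \]
The constants do not depend on $\gamma$, so $\rho$ is simple-stable.
\end{proof}

\begin{proof}[Proof of the corollary]
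Simple-stability is an open condition, by the argument of
\cite[Lemma 3.2]{Min}: the local-to-global principle for quasi-geodesics reduces
it to inequalities on finitely many words. The Q-conditions do not single out
$\beta_1$, so Theorems~\ref{th:main} and~\ref{th:Q} give the identity at every
boundary component.

The trace of a non-trivial element of $\Gamma$ is a non-constant holomorphic
function on the connected manifold
$\mathrm{Hom}(\Gamma,SL(2,\bc))=SL(2,\bc)^{1-\chi(\Sigma)}$, and is therefore an
open map. If $\rho$ satisfies Condition~\ref{cond} but not the Q-conditions, then
some $\gamma\in\cs$ has trace $\pm2$. An arbitrarily small perturbation makes
$\gamma$ elliptic, and Condition~\ref{cond} then fails by
Proposition~\ref{prop:twist}. This identifies the interior.

Schottky representations satisfy (e), since their orbit maps are quasi-isometric
embeddings. The holonomy of a structure with cusps satisfies (c), and so do its
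quasiconformal deformations, which change translation lengths by a bounded
factor. Finally, an arbitrarily small perturbation of such a holonomy makes
$\rho(\beta_1)$ elliptic of infinite order. The perturbed representation is not
discrete, and by openness it satisfies the Q-conditions.
\end{proof}

\end{document}
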